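\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\A}{\mathbf{A}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title{Set-Theoretic Complete Intersections in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A closed subscheme of codimension $c$ in affine space is a \emph{set-theoretic complete intersection} if its underlying set is the zero set of $c$ polynomials. We show that, over any field of characteristic $p>0$, every local complete intersection of pure dimension $d$ in $\A^n$ has this property once $n$ exceeds a number depending only on $p$ and $d$ (Theorem \ref{main}). In particular, every smooth affine variety in characteristic $p$, whatever its dimension, is the reduced scheme of a complete intersection in some affine space.

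Whether all local complete intersections in $\A^n$ are set-theoretic complete intersections is an old question, usually attributed to Murthy; see \cite{Murthy} and \cite{ForsterSurvey} for background. For curves the answer is yes, by Ferrand and Szpiro in $\A^3$ \cite{Ferrand}, \cite{Szpiro} and by Mohan Kumar in $\A^n$ \cite{MK}. In characteristic $p$, Cowsik and Nori proved the same for arbitrary curves \cite{CN}. Surfaces were studied by Bloch, Murthy, and Szpiro \cite{BMS} and by Lyubeznik \cite{Lyubeznik}, and Das settled the case of surfaces over $\overline{\F}_p$ \cite{Das}; see also \cite{MZ}. In arbitrary dimension, Boraty\'nski gave a positive answer when the conormal bundle is trivial \cite{Boratynski}. Lyubeznik showed that $n-1$ equations suffice, and $n-2$ under further hypotheses in characteristic $p$ \cite{Lyubeznik}. I know of no published result which reaches $n-d$ equations for all smooth varieties of a given dimension $d\geq 3$, even if one is free to choose the embedding.

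Our theorem answers the question in positive characteristic and large codimension. It falls short of a complete answer in two ways. The codimension needed is large, and we do not estimate it. And nothing is proved in characteristic zero, where our main tool is false (Remark \ref{charzero}).

By Boraty\'nski's theorem, the problem is to thicken the given subscheme to a local complete intersection with trivial conormal bundle. There are two classical ways to change a conormal bundle by thickening. One can replace a rank one summand by a power of itself, as Ferrand did, and in characteristic $p$ one can replace any summand by its Frobenius pullback. The first method is limited by the supply of line bundles. The second leaves an obstruction which is torsion of order prime to $p$.

We remove that obstruction by finding more line bundles on finite \'etale covers. Namely, for every vector bundle $E$ on an affine scheme over $\F_p$, the direct sum of $p^e$ copies of $E$, for some $e$, is the direct image of a line bundle under a finite \'etale map (Theorem \ref{split}). The same construction shows that $E$ becomes a direct sum of line bundles on a finite \'etale cover. These statements may be of independent interest.

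Section \ref{universal} collects some facts about the variety of idempotent matrices, which carries the universal projective module. Section \ref{etale} shows that certain smooth morphisms in characteristic $p$ acquire a section after a finite \'etale cover. Section \ref{splitting} applies this to prove the splitting theorem just stated. In section \ref{adams} we deduce that every vector bundle, after adding a trivial one, has a finite polynomial map to a trivial bundle of the same rank. Section \ref{stci} turns that map into equations.

Several of the ideas are borrowed. The plan is modeled on the proofs of the Adams conjecture in topology. Power maps on line bundles were used there by Adams \cite{Adams}, the Frobenius map and induced bundles by Quillen \cite{Quillen1}, \cite{Quillen2}, and the transfer for a fiber bundle by Becker and Gottlieb \cite{BG}; compare also Segal \cite{Segal}. The device of adding high $p$th powers to a map, which makes it finite without changing its derivative, goes back to Abhyankar \cite{Abhyankar} and was developed by Kedlaya \cite{Kedlaya} and Achinger \cite{Achinger}. We use a transitive group action to make a morphism smooth, as Kleiman did \cite{Kleiman}.

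\tableofcontents

\section{The variety of idempotent matrices}
\label{universal}

Fix a prime number $p$. All rings are commutative $\F_p$-algebras. Vector bundles have constant finite rank, and on an affine scheme we identify them with projective modules. A smooth variety over a field means a smooth quasi-projective scheme of pure dimension, not necessarily connected. We use the same letter for a vector bundle and its class in $K_0$. For the standard properties of $K_0$, see \cite{FL}.

For a power $q$ of $p$, write $F_q^*M$ for the pullback of a vector bundle $M$ by the endomorphism $a\mapsto a^q$ of the structure sheaf. There is a natural linear map
\begin{equation}
\label{frobmap}
F_q^*M\to \Sym^qM,\qquad a\otimes v\mapsto av^q.
\end{equation}

For $0<r<m$, let $X=X_{r,m}$ be the affine scheme over $\F_p$ of idempotent $m\times m$ matrices of rank $r$, and let $E$ be the image of the universal idempotent. A vector bundle of rank $r$ on an affine scheme which is generated by $m$ elements is a summand of the trivial bundle of rank $m$. It is therefore a pullback of $E$.

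The group $G=GL_m$ acts on $X$ by conjugation, and $X=G/(GL_r\times GL_{m-r})$. So $X$ is smooth, and so is the morphism
\begin{equation}
\label{action}
X\times G\to X\times X,\qquad (x,\gamma)\mapsto (x,\gamma x).
\end{equation}
The bundles $E$ and $\Omega_X$ are $G$-equivariant. Sending an idempotent to its image makes $X$ an affine-space bundle over a Grassmannian. Hence $K_0(X_k)$ is a finitely generated free abelian group for every field $k$.

\begin{lemma}
\label{index}
Let $K\subset K_0(X)$ be the subgroup of classes of rank zero. Then $F_p^*-1\colon K\to K$ is injective, and its cokernel is finite of order prime to $p$.
\end{lemma}

\begin{proof}
By the splitting principle, $F_p^*$ is the Adams operation $\psi^p$. So $F_p^*x\equiv x^p$ modulo $pK_0(X)$. The elements of $K$ are nilpotent, and $K$ is a direct summand of $K_0(X)$. It follows that $F_p^*$ is nilpotent on $K/pK$. The determinant of $F_p^*-1$ on $K$ is therefore $\pm 1$ modulo $p$.
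\end{proof}

\section{Finite \'etale multisections}
\label{etale}

In this section $k$ is any field of characteristic $p$. We consider the following situation:

\medskip
\noindent $(*)$\quad $S$ and $W$ are smooth affine varieties over $k$, the morphism $\mu\colon W\to S$ is smooth of relative dimension $N$, and $\varphi=(\varphi_1,\dots,\varphi_N)\colon W\to \A^N_S$ is a finite morphism over $S$.
\medskip

The map $\varphi$ is flat, being a finite morphism between smooth varieties of the same dimension. So the subscheme $W_0=\varphi^{-1}(0)$ is finite and flat over $S$. We want to replace it by something \'etale over $S$, while keeping track of direct images.

\begin{theorem}
\label{multisection}
In the situation $(*)$, suppose that $\Omega_{W/S}$ is stably free. Then there are a finite \'etale morphism $\pi\colon Z\to S$, a morphism $j\colon Z\to W$ over $S$, and an integer $e\geq 0$ such that
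$$\pi_*j^*L=p^e\,\mu_*(L|_{W_0})\quad\text{in }K_0(S)$$
for every vector bundle $L$ on $W$.
\end{theorem}

We begin with the case where $\Omega_{W/S}$ has a basis of exact forms.

\begin{lemma}
\label{perturb}
In the situation $(*)$, let $g_1,\dots,g_N$ be functions on $W$ whose differentials form a basis of $\Omega_{W/S}$. If $q$ is a sufficiently large power of $p$, then the subscheme
$$Z=\{\varphi_1^q+g_1=\cdots=\varphi_N^q+g_N=0\}\subset W$$
is finite and \'etale over $S$, and $\mu_*(L|_Z)=q^N\mu_*(L|_{W_0})$ in $K_0(S)$ for every vector bundle $L$ on $W$.
\end{lemma}

\begin{proof}
Write $S=\Spec A$ and $W=\Spec B$. Choose finitely many generators $b_j$ of $B$ as a module over $A[\varphi_1,\dots,\varphi_N]$, and write
$$g_ib_j=\sum_l c_{ijl}(\varphi)\,b_l,$$
where the $c_{ijl}$ are polynomials over $A$. Let $q\geq p$ be a power of $p$ which is greater than the total degree of every $c_{ijl}$. Put
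$$C=B[t]/(\varphi_1^q+tg_1,\dots,\varphi_N^q+tg_N).$$
The elements $\varphi^\alpha b_j$ span $C$ over $A[t]$. If some exponent $\alpha_i$ is at least $q$, then the relation
$$\varphi_i^qb_j=-t\sum_l c_{ijl}(\varphi)\,b_l$$
expresses $\varphi^\alpha b_j$ in terms of elements $\varphi^\beta b_l$ with $|\beta|<|\alpha|$. So $C$ is spanned by those $\varphi^\alpha b_j$ with all $\alpha_i<q$. Thus $C$ is finite over $A[t]$.

The morphism $W\times\A^1\to S\times\A^1$ is smooth of relative dimension $N$, and our $N$ equations cut out a finite set in each fiber. They therefore form a regular sequence on each fiber at every point of that set, and so $C$ is flat over $A[t]$. It follows that $L\otimes_BC$ is a vector bundle on $S\times\A^1$, at least over each connected component of $S$. Since $S$ is regular, its restrictions to $t=0$ and $t=1$ have the same class in $K_0(S)$.

At $t=1$ we get the scheme $Z$. It is \'etale over $S$ because $d(\varphi_i^q+g_i)=dg_i$. At $t=0$ we get $B/(\varphi_1^q,\dots,\varphi_N^q)$. Since $\varphi$ is flat, this $B$-module has a filtration with $q^N$ quotients, each isomorphic to $B/(\varphi_1,\dots,\varphi_N)$. This gives the formula.
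\end{proof}

The same lemma can be used to produce a basis of exact forms. For that we need a Noether normalization of the general linear group of suitable degree.

\begin{lemma}
\label{gl}
For each $n\geq 1$ there is a morphism $\kappa\colon GL_n\to\A^{n^2}$ over $\F_p$ which makes $\cO(GL_n)$ a free module over $\cO(\A^{n^2})$ whose rank is a power of $p$.
\end{lemma}

\begin{proof}
As a variety, $GL_n$ is the product $GL_1\times SL_n$. On $GL_1$, with coordinate $u$, take the function $t=u^{p-1}+u^{-1}$. Then $\cO(GL_1)=\F_p[t,u]/(u^p-tu+1)$ is free of rank $p$ over $\F_p[t]$.

For $SL_n$ with $n\geq 2$, let $q\geq n$ be a power of $p$. Change coordinates on the space of matrices $(x_{ij})$ by setting
$$x_{11}=z,\qquad x_{22}=t_2+z^{q-n+1},\qquad x_{ii}=t_i+z\quad (i\geq 3).$$
The product of the diagonal entries is monic of degree $q$ in $z$, and the other terms of the determinant have smaller degree in $z$. So $\cO(SL_n)$ is free of rank $q$ over the polynomial ring in $t_2,\dots,t_n$ and the off-diagonal entries.
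\end{proof}

\begin{lemma}
\label{exact}
Let $W\to S$ be a smooth morphism of smooth affine varieties such that $\Omega_{W/S}$ is free of rank $N\geq 1$. Then there is a finite \'etale morphism $\sigma\colon W'\to W$ such that $\Omega_{W'/S}$ has a basis of exact forms and the class of $\sigma_*\cO_{W'}$ in $K_0(W)$ is a power of $p$.
\end{lemma}

\begin{proof}
Let $\omega$ be a column vector whose entries are a basis of $\Omega_{W/S}$. Let $x$ be a column of $n$ functions whose differentials generate $\Omega_{W/S}$. Then $dx=\xi\omega$ for an $n\times N$ matrix $\xi$. The map $\cO_W^n\to\cO_W^N$ on row vectors given by $\xi$ is surjective, so its kernel is stably free. By appending zeros to $x$ we can make the kernel free. Then $\xi$ consists of the first $N$ columns of an invertible $n\times n$ matrix $\Xi$.

Let $b$ be an $N\times n$ matrix of variables, and let $b^{(p)}$ be the matrix of their $p$th powers. Define an affine open subset
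$$U=\{\det(b^{(p)}\xi)\neq 0\}\subset W\times\A^{Nn}.$$
The map $b\mapsto b^{(p)}\Xi$ from $W\times\A^{Nn}$ to itself is finite and free of rank $p^{Nn}$. The set $U$ is the inverse image under this map of $W\times GL_N\times\A^{N(n-N)}$. Composing with the map of Lemma \ref{gl}, we get a morphism $U\to\A^{Nn}_W$ which is finite and free of $p$-power rank.

The differentials of the entries of $b$ form a basis of $\Omega_{U/W}$. So Lemma \ref{perturb} applies to $U\to W$. It gives a closed subscheme $W'\subset U$, finite and \'etale over $W$, such that the class of $\cO_{W'}$ in $K_0(W)$ is a power of $p$.

On $W'$, consider the column of $N$ functions $g=b^{(p)}x$. We have
$$dg=b^{(p)}dx=b^{(p)}\xi\omega,$$
and the matrix $b^{(p)}\xi$ is invertible. Since $W'$ is \'etale over $W$, the entries of $\omega$ form a basis of $\Omega_{W'/S}$. Hence so do the entries of $dg$.
\end{proof}

\begin{proof} (Theorem \ref{multisection})
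Replacing $W$ by $W\times\A^1$ and $\varphi$ by $\varphi\times\mathrm{id}$ does not change $W_0$. So we can assume that $\Omega_{W/S}$ is free of positive rank. Take $\sigma\colon W'\to W$ as in Lemma \ref{exact}, with $\sigma_*\cO_{W'}=p^a$ in $K_0(W)$. Apply Lemma \ref{perturb} to $W'\to S$ and the finite map $\varphi\circ\sigma$. This gives $Z\subset W'$, finite and \'etale over $S$. Let $j$ be the restriction of $\sigma$ to $Z$. By the projection formula,
$$\pi_*j^*L=q^N\mu_*\big((L\otimes\sigma_*\cO_{W'})|_{W_0}\big)=q^Np^a\,\mu_*(L|_{W_0}).\qedhere$$
\end{proof}

\section{A splitting principle with \'etale covers}
\label{splitting}

The usual splitting principle produces a line bundle quotient of a vector bundle on its projective bundle. For affine schemes in characteristic $p$, a finite \'etale cover is enough. Moreover, the cover can be chosen so that the line bundle remembers the original bundle.

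\begin{theorem}
\label{split}
Let $E$ be a vector bundle of rank $r\geq 1$ on an affine scheme $S$ over $\F_p$. Then there are a finite \'etale morphism $\pi\colon Z\to S$, a line bundle $L$ on $Z$ which is a quotient of $\pi^*E$, and an integer $e\geq 0$ such that
$$\pi_*L\cong E^{\oplus p^e}.$$
\end{theorem}

\begin{proof}
We can assume that $r\geq 2$. The statement is preserved by base change, so it suffices to treat the universal bundle $E$ on $X_{r,m}$.

Let $k$ be the union of the finite fields whose degree over $\F_p$ is a power of $p$. This is an infinite field, and it is enough to prove the theorem for $X=(X_{r,m})_k$. Indeed, a solution over $k$ is defined over some finite subfield $k_0$. Composing with the \'etale map $(X_{r,m})_{k_0}\to X_{r,m}$ then multiplies $p^e$ by the degree of $k_0$.

Let $\rho\colon P=\Proj\Sym E\to X$ be the projective bundle, with its quotient line bundle $\rho^*E\to L=\cO(1)$. Write $T$ for the relative tangent bundle of $\rho$, and $\Omega$ for its dual. These have rank $r-1$. Fix a power $q$ of $p$ with $q\geq\dim X$.

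\begin{lemma}
\label{bertini}
The bundle $F_q^*T$ has a section, transverse to the zero section, whose zero scheme $Y\subset P$ is finite over $X$.
\end{lemma}

\begin{proof}
The bundle $T(-1)$ is a quotient of $\rho^*E^*$. Since $X$ is affine, it is generated by its sections. So $F_q^*T$ is the tensor product of a globally generated bundle with $\cO(q)$, and $\cO(1)$ is very ample on $P$. Hence there is a finite-dimensional space $\Gamma$ of sections of $F_q^*T$ with the following properties over $\overline{k}$. It maps onto the space of $1$-jets at every point of $P$, and it maps onto the direct sum of the fibers at any $q+1$ distinct points of $P$.

By the first property, the sections which vanish at a given point and are not transverse there have codimension
$$(r-1)+(\dim P-(r-1)+1)=\dim P+1$$
in $\Gamma$. So a general section is transverse everywhere.

Now let $\Sigma$ be the variety of tuples $(x,y_0,\dots,y_q,s)$, where $x\in X$, the $y_i$ are distinct points of $\rho^{-1}(x)$, and $s\in\Gamma$ vanishes at all the $y_i$. Each $y_i$ moves in dimension $r-1$. By the second property, each imposes $r-1$ independent conditions on $s$. So $\dim\Sigma=\dim X+\dim\Gamma$, and the general fiber of $\Sigma\to\Gamma$ has dimension at most $\dim X$. But if $s$ has infinitely many zeros in some fiber of $\rho$, then the fiber of $\Sigma$ over $s$ has dimension at least $q+1>\dim X$. So the zero scheme of a general section is quasi-finite over $X$. Being proper over $X$, it is finite. Since $k$ is infinite, we can choose such a section over $k$.
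\end{proof}

Thus $Y$ is a smooth affine variety, and the map $f\colon Y\to X$ is finite and flat. The conormal bundle of $Y$ in $P$ is $F_q^*\Omega$. Omitting restrictions from the notation, we have
\begin{equation}
\label{cotY}
\Omega_Y=f^*\Omega_X+\Omega-F_q^*\Omega\quad\text{in }K_0(Y).
\end{equation}

We next cancel the last two terms. Since $Y$ is affine, there is a vector bundle $\Omega'$ on $Y$ with $\Omega\oplus\Omega'\cong\cO_Y^s$ for some $s$. Put
$$Y_1=\Spec\Sym(F_q^*\Omega\oplus\Omega').$$
This is a vector bundle over $Y$, and we also write $f$ for its map to $X$. By \eqref{cotY},
\begin{equation}
\label{cotY1}
\Omega_{Y_1}=f^*\Omega_X+s\quad\text{in }K_0(Y_1).
\end{equation}
The identity of $F_q^*\Omega$, together with the map \eqref{frobmap} for $\Omega'$, gives a linear map
$$\cO_Y^s\cong F_q^*\Omega\oplus F_q^*\Omega'\to\Sym(F_q^*\Omega\oplus\Omega').$$
That is, we get a morphism $h\colon Y_1\to\A^s$. Locally on $Y$, the resulting map $Y_1\to Y\times\A^s$ raises some of the coordinates to the $q$th power and keeps the others. So
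$$(f,h)\colon Y_1\to X\times\A^s$$
is finite.

For a vector bundle $M$, let $\theta(M)$ be the quotient of $\Sym M$ by the ideal generated by the image of \eqref{frobmap}. This is a vector bundle of rank $q^{\operatorname{rank}M}$, and $\theta(M\oplus M')=\theta(M)\otimes\theta(M')$. The scheme $Y_0=h^{-1}(0)$ is $\Spec\theta(\Omega')$.

\begin{lemma}
\label{transfer}
In $K_0(X)$, we have $f_*(L|_{Y_0})=q^sE$.
\end{lemma}

\begin{proof}
Write $\lambda_{-1}M=\sum(-1)^i\Lambda^iM$. We claim that
\begin{equation}
\label{bott}
\lambda_{-1}(F_q^*\Omega)=\theta(\Omega)\,\lambda_{-1}(\Omega)\quad\text{in }K_0(P).
\end{equation}
It is enough to check this after pulling back to $\Spec\Sym\Omega$. There the Koszul resolutions show that $\lambda_{-1}(\Omega)$ is the class of the zero section, and that $\lambda_{-1}(F_q^*\Omega)$ is the class of the subscheme $\Spec\theta(\Omega)$. Filtering $\theta(\Omega)$ by degree gives \eqref{bott}.

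Since $K_0(X)$ is torsion-free, we can now compute with rational coefficients. The class $\theta(\Omega)$ has nonzero rank, so it is invertible in $K_0(P)\otimes\Q$. On $Y$ we have $\theta(\Omega)\theta(\Omega')=q^s$. The class of $\cO_Y$ in $K_0(P)$ is $\lambda_{-1}(F_q^*\Omega)$. By the projection formula and \eqref{bott},
$$f_*(L|_{Y_0})=q^s\rho_*\big(\lambda_{-1}(F_q^*\Omega)\,\theta(\Omega)^{-1}L\big)=q^s\sum_{i=0}^{r-1}(-1)^i\rho_*(\Lambda^i\Omega\otimes L).$$
The term with $i=0$ is $\rho_*L=E$. For $1\leq i\leq r-1$, the Euler sequence gives an exact sequence
$$0\to\Lambda^i\Omega\otimes L\to\rho^*\Lambda^iE\otimes\cO(1-i)\to\cdots\to\rho^*\Lambda^2E\otimes\cO(-1)\to\rho^*E\to L\to 0.$$
The bundles $\cO(-1),\dots,\cO(1-i)$ have no cohomology on the fibers of $\rho$, and the last map induces an isomorphism on direct images. So the terms with $i\geq 1$ vanish.
\end{proof}

The map $Y_1\to X$ has all the properties required by Theorem \ref{multisection} except that it need not be smooth. We correct this using the action of $G=GL_m$. Let
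$$W=Y_1\times G,\qquad \mu\colon W\to X,\quad \mu(y,\gamma)=\gamma f(y).$$
The map $W\to Y_1\times X$ sending $(y,\gamma)$ to $(y,\gamma f(y))$ is a base change of \eqref{action}, and $Y_1$ is smooth. So $\mu$ is smooth, of relative dimension $N=s+m^2$. Since $\Omega_X$ is equivariant, $\mu^*\Omega_X$ is isomorphic to the pullback of $f^*\Omega_X$ to $W$. By \eqref{cotY1}, the class of $\Omega_{W/X}$ in $K_0(W)$ is $N$. As $W$ is affine, $\Omega_{W/X}$ is stably free.

With $\kappa$ as in Lemma \ref{gl}, define
$$\varphi\colon W\to X\times\A^s\times\A^{m^2},\qquad \varphi(y,\gamma)=(\gamma f(y),\,h(y),\,\kappa(\gamma)).$$
This is the composite of the finite map $(f,h)\times\mathrm{id}_G$, the automorphism $(x,v,\gamma)\mapsto(\gamma x,v,\gamma)$ of $X\times\A^s\times G$, and the finite map $\mathrm{id}\times\kappa$. So $\varphi$ is finite, and we are in the situation $(*)$.

We have $W_0=Y_0\times G_0$, where $G_0=\kappa^{-1}(0)$ is a finite $k$-scheme of length $p^a$ for some $a$. Let us push $L|_{W_0}$ forward to $X$ in three steps. By Lemma \ref{transfer}, its direct image on $X\times G_0$ under $f\times\mathrm{id}$ has class $q^s$ times the pullback of $E$. That class is fixed by the automorphism $(x,\gamma)\mapsto(\gamma x,\gamma)$, because $E$ is equivariant. Projecting to $X$, we find that
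$$\mu_*(L|_{W_0})=p^aq^sE.$$

Theorem \ref{multisection} now gives a finite \'etale morphism $\pi\colon Z\to X$ and a map $j\colon Z\to W$ over $X$ such that $\pi_*j^*L=p^eE$ in $K_0(X)$ for some $e$. On $W$, the line bundle $L$ is a quotient of $f^*E$, which is isomorphic to $\mu^*E$ by equivariance. So $j^*L$ is a quotient of $\pi^*E$.

Finally, we can replace $Z$ by a disjoint union of a $p$-power number of copies of itself, so as to make $p^er>\dim X$. Bass's cancellation theorem says that stably isomorphic projective modules over a Noetherian ring are isomorphic if their rank is greater than the dimension of the ring (\cite{Bass}, Chapter IV). Hence $\pi_*j^*L\cong E^{\oplus p^e}$.
\end{proof}

\begin{corollary}
Every vector bundle on an affine scheme over $\F_p$ becomes a direct sum of line bundles after a surjective finite \'etale base change.
\end{corollary}

\begin{proof}
The map $\pi$ in Theorem \ref{split} has degree $p^er$, so it is surjective. Since $Z$ is affine, the surjection $\pi^*E\to L$ splits. Now use induction on the rank.
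\end{proof}

\begin{remark}
\label{charzero}
Nothing of this kind holds in characteristic zero. The complex variety of idempotents of rank $r$ is simply connected, and its Picard group is generated by $\det E$. Suppose that a direct sum of copies of $E$ were the direct image of a line bundle under a finite \'etale map. Then it would be a sum of powers of $\det E$, and so $c_2(E)$ would be a rational multiple of $c_1(E)^2$. That is false when $2\leq r\leq m-2$.
\end{remark}

\section{Finite maps between vector bundles}
\label{adams}

We now use Theorem \ref{split} to construct polynomial maps from a given vector bundle to a trivial one.

\begin{definition}
Let $M$ and $M'$ be vector bundles of the same rank over a ring, and let $\nu\geq 1$. A \emph{system of parameters of degree $\nu$} for $M$ is a linear map $M'\to\Sym^\nu M$ whose image generates an ideal of $\Sym M$ containing $\Sym^NM$ for some $N$.
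\end{definition}

Geometrically, this is a homogeneous polynomial map $\Spec\Sym M\to\Spec\Sym M'$ which vanishes only along the zero section. Systems of parameters are preserved by base change. The identity of $M$ is one of degree $1$. We need two further examples.

\begin{example}
\label{exfrob}
The map $F_p^*M\to\Sym^pM$ of \eqref{frobmap} is a system of parameters of degree $p$. In a local basis $z_1,\dots,z_r$ of $M$, its image is spanned by $z_1^p,\dots,z_r^p$.
\end{example}

\begin{example}
\label{exetale}
Let $\pi\colon Z\to S$ be a finite \'etale map of constant degree between affine schemes, and let $L$ be a line bundle on $Z$. For every $\nu\geq 1$ there is a system of parameters
$$\pi_*(L^\nu)\to\Sym^\nu(\pi_*L).$$
Indeed, \'etale locally on $S$ the cover is trivial, and $\pi_*L$ is the direct sum of line bundles $L_i$ indexed by the sheets. Take the inclusion of $\bigoplus L_i^\nu$ in $\Sym^\nu(\bigoplus L_i)$. It does not depend on the numbering of the sheets, so it descends to $S$. In a local basis $z_i$ of the $L_i$, its image is spanned by the $z_i^\nu$.
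\end{example}

\begin{theorem}
\label{parameters}
For all $0<r<m$ there is an integer $t=t(p,r,m)$ with the following property. Let $E$ be a vector bundle of rank $r$, generated by $m$ elements, over an $\F_p$-algebra $A$. Then there are a decomposition
$$E\oplus A^t=M_1\oplus M_2\oplus M_3$$
and systems of parameters $M_i'\to\Sym^{\nu_i}M_i$ such that $M_1'\oplus M_2'\oplus M_3'$ is free.
\end{theorem}

\begin{proof}
It suffices to treat the universal bundle $E$ on $X=X_{r,m}$. As in Lemma \ref{index}, let $K$ be the group of classes of rank zero in $K_0(X)$. Put $K'=(F_p^*-1)K$. The index $D$ of $K'$ in $K$ is finite and prime to $p$.

Choose $\pi\colon Z\to X$ and $L$ as in Theorem \ref{split}, so that $\pi_*L=p^eE$. Since $\pi$ is \'etale, its relative Frobenius morphism is an isomorphism. So $F_p^*\pi_*\cO_Z\cong\pi_*\cO_Z$. By the injectivity in Lemma \ref{index}, it follows that $\pi_*\cO_Z=p^er$ in $K_0(X)$.

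The class $L-1$ in $K_0(Z)$ is nilpotent, say $(L-1)^{\delta+1}=0$. Let $\nu=D\cdot\delta!$. For $1\leq i\leq\delta$, the binomial coefficient $\binom{\nu}{i}=\frac{\nu}{i}\binom{\nu-1}{i-1}$ is a multiple of $D$. Therefore
$$\pi_*(L^\nu)-p^er=\sum_{i=1}^{\delta}\binom{\nu}{i}\pi_*\big((L-1)^i\big)$$
lies in $DK$, and hence in $K'$. This gives
$$\pi_*(L^\nu)-\pi_*L\equiv p^e(r-E)\pmod{K'}.$$

Choose a positive integer $a$ with $ap^e\equiv 1\pmod D$. Let
$$M_1=(\pi_*L)^{\oplus a},\qquad M_1'=(\pi_*(L^\nu))^{\oplus a},$$
with the system of parameters given by Example \ref{exetale} for the disjoint union of $a$ copies of $Z$. Then $r-E-(M_1'-M_1)$ lies in $K'$. Since $X$ is affine, every element of $K$ is the class of a vector bundle minus its rank. So there is a vector bundle $M_2$ such that
\begin{equation}
\label{balance}
r-E=(M_1'-M_1)+(F_p^*M_2-M_2)\quad\text{in }K_0(X).
\end{equation}
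Let $M_2'=F_p^*M_2$, with the system of parameters of Example \ref{exfrob}.

Choose a vector bundle $C$ such that $M_1\oplus M_2\oplus C\cong\cO_X^t$. Let $M_3=M_3'=E\oplus C$, with the identity map as system of parameters. Then $M_1\oplus M_2\oplus M_3\cong E\oplus\cO_X^t$. By \eqref{balance}, the class of $M_1'\oplus M_2'\oplus M_3'$ is $r+t$, so this bundle is stably free. It becomes free when we add a large enough trivial summand to $C$ and increase $t$ accordingly.
\end{proof}

\section{Set-theoretic complete intersections}
\label{stci}

Say that a proper ideal $I$ in a Noetherian ring $R$ is a \emph{local complete intersection of height $c$} if $I_{\mathfrak p}$ is generated by a regular sequence of length $c$ for every prime $\mathfrak p\supset I$. The conormal module $I/I^2$ is then a vector bundle of rank $c$ over $R/I$.

\begin{theorem}
\label{main}
For every prime number $p$ and integer $d\geq 0$, there is an integer $c(p,d)$ with the following property. Let $k$ be a field of characteristic $p$, and let $I\subset k[x_1,\dots,x_n]$ be a local complete intersection of height $c=n-d$. If $c\geq c(p,d)$, then there are polynomials $f_1,\dots,f_c$ such that
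$$\sqrt{I}=\sqrt{(f_1,\dots,f_c)}.$$
\end{theorem}

The polynomial ring enters only at the last step. The rest of the argument proves the following.

\begin{theorem}
\label{thicken}
For every $p$ and $d$, there is an integer $c(p,d)$ with the following property. Let $R$ be a Noetherian $\F_p$-algebra, and let $I\subset R$ be a local complete intersection of height $c\geq c(p,d)$ with $\dim R/I\leq d$. Then there is a local complete intersection $J\subset I$ of height $c$ such that $\sqrt J=\sqrt I$ and $J/J^2$ is free over $R/J$.
\end{theorem}

\begin{proof} (Theorem \ref{thicken})
We can assume that $d\geq 1$. Let $c(p,d)=d+t(p,d,2d)+2$, where $t$ is as in Theorem \ref{parameters}, and put $A=R/I$.

By Serre's splitting theorem, a projective $A$-module of rank greater than $d$ has a free summand of rank one (\cite{Bass}, Chapter IV). So $I/I^2\cong E\oplus A^{c-d}$ for a vector bundle $E$ of rank $d$. By Forster's theorem, a projective $A$-module of rank $r$ is generated by $r+d$ elements \cite{Forster}. So $E$ is generated by $2d$ elements. Apply Theorem \ref{parameters} to $E$, and add the remaining free summand of $I/I^2$ to both $M_3$ and $M_3'$. We obtain a decomposition
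$$I/I^2=M_1\oplus M_2\oplus M_3$$
and systems of parameters $M_i'\to\Sym^{\nu_i}M_i$ with $M_1'\oplus M_2'\oplus M_3'\cong A^c$.

Choose $N\geq\max\nu_i$ so large that the images of the $M_i'$ generate an ideal of $\Sym(I/I^2)$ containing $\Sym^N(I/I^2)$. Projective modules lift along a nilpotent ideal, so each $M_i'$ lifts to a finitely generated projective module $\widetilde M_i$ over $R/I^{N+1}$. By projectivity, the composite
$$\widetilde M_i\to M_i'\to\Sym^{\nu_i}(I/I^2)\to I^{\nu_i}/I^{\nu_i+1}$$
lifts to a map $\widetilde M_i\to I^{\nu_i}/I^{N+1}$. Let $J$ be the ideal with $I^{N+1}\subset J\subset I$ such that $J/I^{N+1}$ is the sum of the images of these three maps.

By the choice of $N$, the module $I^N/I^{N+1}$ is spanned by products of elements of $I^{N-\nu_i}$ with elements in the image of $\widetilde M_i$. So $I^N\subset J$. It follows that $\sqrt J=\sqrt I$, and also that $I^{N+1}\subset IJ$. The surjection $\bigoplus\widetilde M_i\to J/I^{N+1}$ therefore induces a surjection
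\begin{equation}
\label{gens}
A^c\cong M_1'\oplus M_2'\oplus M_3'\to J/IJ.
\end{equation}

Let $\mathfrak p$ be a prime containing $I$. By \eqref{gens} and Nakayama's lemma, $J_{\mathfrak p}$ is generated by $c$ elements. It has the same radical as $I_{\mathfrak p}$, and so it has grade $c$. Hence those $c$ elements form a regular sequence. Thus $J$ is a local complete intersection of height $c$, and $J/J^2$ is a vector bundle of rank $c$ over $R/J$. Since $I/J$ is nilpotent, \eqref{gens} shows that $J/J^2$ is generated by $c$ elements. So it is free.
\end{proof}

\begin{proof} (Theorem \ref{main})
Let $R=k[x_1,\dots,x_n]$, so that $\dim R/I=d$. Take $c(p,d)$ and $J$ as in the preceding proof. Mohan Kumar showed that if $J$ is an ideal in a polynomial ring over a field, and the minimal number of generators of $J/J^2$ is at least $\dim R/J+2$, then $J$ is generated by that same number of elements \cite{MK}. Here $J/J^2$ is free of rank $c\geq d+2$. So $J=(f_1,\dots,f_c)$ for some polynomials $f_i$.
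\end{proof}

Any local complete intersection can be brought into the range of Theorem \ref{main} by adding variables.

\begin{corollary}
Let $V\subset\A^n$ be a local complete intersection of pure dimension $d$ over a field of characteristic $p$. Then $V\times\{0\}$ is a set-theoretic complete intersection in $\A^{n+t}$ for all $t\geq c(p,d)$. In particular, every smooth affine variety over a field of positive characteristic is isomorphic to the reduced scheme of a complete intersection in affine space. \qed
\end{corollary}

\end{document}
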